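\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pss}[2]{\langle #1,#2\rangle}

\title{On tridiagonal operators without invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Invariant Subspace Problem for tridiagonal operators in the
negative: there is a bounded tridiagonal operator on $\ell_2(\N)$ without
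non-trivial invariant closed subspace. Its matrix has real entries and zero
diagonal, so it is the sum of a weighted shift and the adjoint of a weighted
shift, and its square has a reducing subspace. We also construct a tridiagonal
operator for which every non-zero vector is supercyclic. The proofs combine the
tower scheme of the recent Hilbert space counterexample with a new inductive
step, based on folding and on a nilpotent completion theorem for tridiagonal
matrices.
\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be the Hilbert space $\ell_2(\N)$ over $\K=\R$ or $\C$, with canonical
basis $(e_j)_{j\ge0}$. We study the orbits of \emph{tridiagonal} operators on
$H$, that is, of bounded operators of the form
\[
Te_j=a_je_{j+1}+b_je_j+c_{j-1}e_{j-1}\qquad(j\ge0,\quad e_{-1}=0).
\]
A vector $x$ is \emph{cyclic} for $T$ if its orbit $\{T^nx\ ;\ n\ge0\}$ spans a
dense subspace. It is \emph{supercyclic} if the scalar multiples of its orbit
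are dense, and \emph{hypercyclic} if the orbit is dense. Thus $T$ has no
non-trivial invariant closed subspace (resp.\ subset) exactly when all non-zero
vectors are cyclic (resp.\ hypercyclic).

The first operators without non-trivial invariant closed subspaces or subsets,
due to Enflo \cite{E} and Read \cite{R1}, \cite{R2}, act on non-reflexive
spaces. Grivaux and Roginskaya \cite{GR} transferred a large part of Read's
method to the Hilbert space, where they obtained operators whose orbit closures
are subspaces and form a chain. In \cite{GR2} they located the point at which
this method needs non-reflexivity. In December 2026 a counterexample to the
Invariant Subspace Problem on the Hilbert space was given by Claude \cite{C}. It
is a norm limit of amplified nilpotent matrices, organized in a \emph{tower}.
Real, quasinilpotent and quasidiagonal versions are constructed in \cite{B}, and
versions on $L^p$ in \cite{MG}. A solution of the Invariant Subset Problem on
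the Hilbert space is announced in \cite{BCNR}.

How simple can a counterexample be? A bidiagonal matrix is triangular and so has
invariant subspaces. Tridiagonal matrices are therefore the first case to
consider. This class was studied by Atzmon and Godefroy \cite{AG} and by Grivaux
\cite{G} through moment sequences; see also \cite{AGK} and \cite{GGT}. Their
method gives a non-trivial invariant closed subspace when the entries are real
and $a_jc_j\ge0$ for every $j$. As far as we know, the problem for general
tridiagonal operators has remained open. The examples of \cite{C} and \cite{B}
do not decide it. Their inductive step gives no control of the bandwidth,
whereas tridiagonality is a severe restriction: the words of length at most $k$
in $T$ and $T^*$ must send $e_0$ into a space of dimension $k+1$. Our main result
settles the problem, and shows that the sign condition above cannot be removed.

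\begin{theorem}\label{th1}
There exist bounded sequences $(a_j)_{j\ge0}$ and $(c_j)_{j\ge0}$ of real
numbers such that the operator
\[
Te_j=a_je_{j+1}+c_{j-1}e_{j-1}\qquad(j\ge0)
\]
has no non-trivial invariant closed subspace, either on the real or on the
complex space $\ell_2(\N)$. Moreover $T$ is quasinilpotent.
\end{theorem}

The inductive step is described in Section \ref{sec2}. It rests on a completion
theorem for finite tridiagonal matrices, proved in Section \ref{sec3}. Theorem
\ref{th1} is deduced in Section \ref{sec4}.

Since its diagonal vanishes, $T$ exchanges the two spaces
$H_{\mathrm{ev}}=\overline{\mathrm{sp}}[e_{2j}\ ;\ j\ge0]$ and
$H_{\mathrm{ev}}^{\perp}$. So invariant subspaces need not pass to square roots:

\begin{corollary}\label{cor}
There is an operator $T$ on $H$ without non-trivial invariant closed subspace
such that $T^2$ has a non-trivial reducing subspace.
\end{corollary}

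In Section \ref{sec5} we insert a second kind of step. It is a projective
counterpart of the (c)-fan of \cite{R2} and \cite{GR}, in that it makes
normalized powers of $T$ approximate prescribed polynomials in $T$. This removes
all invariant closed cones, convex or not.

\begin{theorem}\label{th2}
For $\K=\R$ and for $\K=\C$ there exists a tridiagonal operator $U$ on $H$ such
that $\{\lambda U^nx\ ;\ \lambda>0,\ n\ge0\}$ is dense in $H$ for every
$x\ne0$. In particular, every non-zero vector is supercyclic for $U$.
\end{theorem}

We close with a comment on what is borrowed and what is left open. The idea of a
tower, the three conditions of Definition \ref{defext} and the averaging
argument of Section \ref{sec4} come from \cite{C}, as presented in
\cite[Section 2]{B}. We adapt and reprove them, so no result of these preprints
is assumed. Formula \eqref{fold} is a matrix form of the folding lemma for
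continued fractions (see \cite{PS}). The new ingredient is the construction of
the steps within the class of tridiagonal matrices. Our operators are
quasinilpotent, so they do have invariant closed subsets. We do not know whether
all non-zero vectors can be hypercyclic for a tridiagonal operator.

\section{Separating two copies of a matrix: the role of the fold}\label{sec2}

In what follows, tridiagonal matrices have their entries in $\K$, but they always
act on the complex Euclidean space $\C^n=\mathrm{sp}[e_0,\dots,e_{n-1}]$.

\subsection{Chains and blocks}
A \emph{chain} of size $n$ is a matrix $t$ such that
\[
te_j=a_je_{j+1}+c_{j-1}e_{j-1}\qquad(0\le j<n,\quad e_{-1}=e_n=0),
\]
where the \emph{forward entries} $a_0,\dots,a_{n-2}$ and the \emph{backward
entries} $c_0,\dots,c_{n-2}$ are all non-zero. The numbers $a_jc_j$ are the
\emph{products} of $t$. A \emph{block} is a nilpotent chain. We put
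$\chi_t(z)=\det(z-t)$. We denote by $\chi_t^\sharp$ (resp.\ $\chi_t^\flat$) the
characteristic polynomial of the matrix obtained by deleting the first (resp.\
last) row and column of $t$; it equals $1$ if $n=1$.

Let $B$ and $C$ be chains of sizes $n$ and $m$, and let $a,c\ne0$. To
\emph{join} $B$ to $C$ by the \emph{link} $(a,c)$ is to form the chain $S$ of
size $n+m$ which agrees with $B\oplus C$, except that it has $a_{n-1}=a$ and
$c_{n-1}=c$. Expanding the determinant gives
\begin{equation}\label{join}
\chi_S=\chi_B\,\chi_C-ac\,\chi_B^\flat\,\chi_C^\sharp.
\end{equation}
The next fact follows by induction from \eqref{join} and from the definition.

\begin{fact}\label{fchain}
Let $t$ be a chain of size $n$. Then $\chi_t$ has the parity of $n$ and is
coprime to $\chi_t^\sharp$ and to $\chi_t^\flat$. For $j<n$ we have
$e_j=f_j(t)e_0$ for a polynomial $f_j$ of degree $j$, so $e_0$ is cyclic. If $t$
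is a block, then $\chi_t^\sharp(0)\ne0$, $\chi_t^\flat(0)\ne0$, and $n$ is odd.
\end{fact}

Let $J$ be the matrix which reverses the order of the coordinates. A \emph{fold}
of $t$ is obtained by joining, in this order, $t$, the $1\times1$ zero matrix and
$JtJ$. If the two links have products $\kappa_1$ and $\kappa_2$, expansion along
the middle row shows that the fold has characteristic polynomial
\begin{equation}\label{fold}
\chi_t(z)\bigl(z\chi_t(z)-(\kappa_1+\kappa_2)\chi_t^\flat(z)\bigr).
\end{equation}
Taking $\kappa_2=-\kappa_1$ and starting from the $1\times1$ zero matrix, we
obtain:

\begin{fact}\label{fsize}
There are blocks of size $2^j-1$ for every $j\ge1$.
\end{fact}

\subsection{Extensions of a block}
For a block $t$ of size $d$ we put
\[
\A(t)=\{q(t)\ ;\ q\in\C[z],\ q(0)=0,\ \|q(t)\|\le1\}.
\]
Each $A\in\A(t)$ equals $q_A(t)$ for a unique polynomial $q_A$ of degree less
than $d$. We have $q_A(0)=0$, and the coefficients of $q_A$ are bounded
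independently of $A$.

For $N>d$ we shall use two kinds of pairs of maps $V_\pm:\C^N\to\C^d$.

$\bullet$ \emph{First kind.} Both $V_+$ and $V_-$ are the projection onto the
first $d$ coordinates.

$\bullet$ \emph{Second kind} (for $N>2d$). We write $x\in\C^N$ as
$(u,\lambda,v,x')$, where $u=(x_0,\dots,x_{d-1})$, $\lambda=x_d$,
$v=(x_{2d},x_{2d-1},\dots,x_{d+1})$, and $x'$ collects the other coordinates.
Note that $v$ is read backwards. We put $V_\pm x=u\pm v$.

In both cases
\begin{equation}\label{aver}
V_\pm x=x\quad(x\in\C^d),\qquad
\tfrac12\bigl(\|V_+x\|^2+\|V_-x\|^2\bigr)\le\|x\|^2\quad(x\in\C^N).
\end{equation}
For $d\times d$ matrices $A_+$ and $A_-$ let
\[
A_+\boxplus A_-=\tfrac12\bigl(V_+^*A_+V_++V_-^*A_-V_-\bigr).
\]
By \eqref{aver}, this matrix has norm at most $\max\|A_\pm\|$. The matrix
$A\boxplus A$ is $A\oplus0$ for the first kind, and
$A\oplus0\oplus JAJ\oplus0$ for the second.

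\begin{definition}\label{defext}
Let $\tau>0$. A block $S$ of size $N>d$, together with such a pair $V_\pm$, is a
\emph{$\tau$-extension} of $t$ if
\begin{enumerate}
\item[(E1)] $\|S-t\boxplus t\|\le\tau$;
\item[(E2)] for all $A_+,A_-\in\A(t)$ there is $A\in\A(S)$ with
$\|A-A_+\boxplus A_-\|\le\tau$.
\end{enumerate}
The extension is \emph{connecting}, with constant $\mu>0$, if moreover
\begin{enumerate}
\item[(E3)] whenever $\|x\|,\|y\|\le2$ and $\|V_-x\|,\|V_+y\|\ge1/2$, there is
$A\in\A(S)$ with $\re\pss{Ax}{y}\ge\mu$.
\end{enumerate}
\end{definition}

The aim of this section is the following result.

\begin{proposition}\label{pstep}
Every block of size $d\ge3$ has a connecting $\tau$-extension, for every
$\tau>0$.
\end{proposition}

We shall fold $t$ with two equal small links. The fold acts exactly as $t$ on
antisymmetric vectors. On symmetric vectors it is close to $t\oplus0$ but
invertible, so polynomials can tell the two copies of $t$ apart. The fold is not
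nilpotent, and we must repair this without disturbing it. The next proposition,
proved in Section \ref{sec3}, does so by attaching a small chain, the
\emph{tail}, through a much smaller link. Convergence of polynomials always means
convergence of the coefficients, the degrees being bounded.

\begin{proposition}\label{ptail}
Let $k<n$ be odd positive integers and let $0\le l\le n$. For every small
$\rho>0$ let $B=B_\rho$ be a chain of size $n$. Suppose that
\[
\chi_B(\rho\zeta)=\rho^n\zeta^kX_\rho(\zeta),\qquad
\chi_B^\flat(\rho\zeta)=\rho^lY_\rho(\zeta),
\]
where $X_\rho$ and $Y_\rho$ are polynomials which converge to $X$ and $Y$ as
$\rho\to0$, with $X(0)\ne0$ and $Y$ coprime to $\zeta X$. Put
\[
\Lambda=\rho^{-1/(n+1)},\qquad\delta=\rho\Lambda=\Lambda^{-n}.
\]
Then there are an integer $m$ and, for every small $\rho$, a chain $C$ of size
$m$ and a link $(a,c)$ such that:
\begin{enumerate}
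\item[(i)] joining $B$ to $C$ by $(a,c)$ gives a block $S$;
\item[(ii)] the forward entries of $C$ equal $\delta$, and its backward entries
are $O(\delta)$;
\item[(iii)] $|a|=|c|=o(\rho^n)$.
\end{enumerate}
\end{proposition}

\subsection{Construction of the fold}
Let $t$ be a block of size $d\ge3$. Put $n=2d+1$ and
$\kappa=\rho^{d+1}/\chi_t^\flat(0)$. Let $\alpha=|\kappa/2|^{1/2}$ and
$\alpha'=\kappa/(2\alpha)$. In the coordinates $(u,\lambda,v)$ of $\C^n$, define
\[
B(u,\lambda,v)=\bigl(tu+\alpha'\lambda e_{d-1},\ \alpha(u_{d-1}+v_{d-1}),\
tv+\alpha'\lambda e_{d-1}\bigr).
\]
This is a fold of $t$ with $\kappa_1=\kappa_2=\kappa/2$. Let $\psi$ be the
characteristic polynomial of $t$ with both its first and its last index deleted.
Expansion along the middle row gives
\[
\chi_B=z^d\bigl(z^{d+1}-\kappa\chi_t^\flat\bigr),\qquad
\chi_B^\flat=z^{d+1}\chi_t^\sharp-\frac\kappa2\,\chi_t^\flat\chi_t^\sharp
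-\frac\kappa2\,z^d\psi.
\]
Hence Proposition \ref{ptail} applies, with $k=d$, $l=d+1$ and
\[
X=\zeta^{d+1}-1,\qquad Y=\chi_t^\sharp(0)\bigl(\zeta^{d+1}-\tfrac12\bigr).
\]
Let $S$ be the resulting block. Its size $N=n+m$ does not depend on $\rho$.

As $\rho\to0$, $B$ tends to $B_0=t\oplus0\oplus JtJ$. The space $\C^n$ is the
orthogonal sum of the $B$-invariant subspaces $F_-=\{(u,0,-u)\}$ and
$F_+=\{(u,\lambda,u)\}$. Choose a polynomial $\theta$, independent of $\rho$,
with $\theta\chi_t^\flat\equiv1$ modulo $z^d$, and put
\[
g(z)=\kappa^{-1}z^{d+1}\theta(z).
\]

\begin{fact}\label{fproj}
As $\rho\to0$, $g(B)$ tends to the orthogonal projection $E$ onto $F_+$.
\end{fact}

\begin{proof}
On $F_-$ the matrix $B$ acts as $t$, so $g(B)=0$ there. The characteristic
polynomial of $B|_{F_+}$ is therefore $z^{d+1}-\kappa\chi_t^\flat$. Hence on
$F_+$ we have $g(B)=(\theta\chi_t^\flat)(B)$. This tends to
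$(\theta\chi_t^\flat)(B_0)$, which is the identity because $B_0^d=0$.
\end{proof}

\subsection{Proof of Proposition \ref{pstep}}
We take the maps $V_\pm$ of the second kind, and show that $S$ works when $\rho$
is small. Condition (E1) is clear, since $S\to B_0\oplus0=t\boxplus t$.

\smallskip
$\bullet$ \emph{Condition} (E2). Let $A_\pm\in\A(t)$, write $q_\pm=q_{A_\pm}$,
and put
\[
q=q_-+(q_+-q_-)g.
\]
All the estimates below are uniform in $A_\pm$. The polynomial $q$ vanishes at
$0$, has bounded degree, and has coefficients $O(\rho^{-d-1})$. By (iii),
\[
\|q(S)-q(B)\oplus q(C)\|=o(\rho^{n-d-1})\to0.
\]
By (ii), $\|C\|=O(\delta)$. Since $q_\pm(0)=0$, it follows that
\[
\|q(C)\|=O\bigl(\delta+\delta^{d+2}\rho^{-d-1}\bigr)
=O(\delta\Lambda^{d+1})=O(\Lambda^{-d})\to0.
\]
By Fact \ref{fproj}, $q(B)$ tends to $q_-(B_0)(I-E)+q_+(B_0)E$. As $q_+(0)=0$,
this limit, extended by zero to $\C^N$, is $A_+\boxplus A_-$. So for small $\rho$
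we have $\|q(S)-A_+\boxplus A_-\|\le\tau/2$. Then $A=q(S)/(1+\tau/2)$ belongs to
$\A(S)$ and satisfies (E2).

\smallskip
$\bullet$ \emph{An intertwining map.} The vector $e_0$ is cyclic for $S$, the
minimal polynomial of $S$ is $z^N$, and $t^N=0$. So the formula
\[
\Gamma\bigl(p(S)e_0\bigr)=p(t)e_0\qquad(p\in\C[z])
\]
defines a linear map $\Gamma:\C^N\to\C^d$ with $\Gamma S=t\Gamma$. We claim that
$\|\Gamma-V_-\|\to0$.

On $\C^n$ we have $V_-B=tV_-$. For $j<n$ we have $e_j=f_j(B)e_0=f_j(S)e_0$ with
$\deg f_j=j$. Hence $\Gamma e_j=f_j(t)e_0=V_-e_j$ for $j<n$. It remains to show
that the vectors $h_j=\Gamma e_{n+j}$, $0\le j<m$, tend to zero. Applying
$\Gamma$ to $Se_{n-1}=Be_{n-1}+ae_n$ gives $h_0=0$. Let $c'_0,c'_1,\dots$ be the
backward entries of $C$. Applying $\Gamma$ to $Se_n,Se_{n+1},\dots$ gives
\[
h_1=-\frac c\delta\,V_-e_{n-1},\qquad
h_{j+1}=\frac t\delta\,h_j-\frac{c'_{j-1}}\delta\,h_{j-1}\quad(1\le j\le m-2).
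\]
By (ii), each $h_j$ is obtained by applying to $h_1$ a polynomial in $t/\delta$
with bounded coefficients. Since $t^d=0$, we get $\|h_j\|=O(|c|\delta^{-d})$,
which tends to zero by (iii). This proves the claim.

\smallskip
$\bullet$ \emph{Condition} (E3). Let $x$ and $y$ be as in (E3), and let $\rho$ be
small, independently of $x$ and $y$. By the claim, $\Gamma x\ne0$. So
$x=p(S)e_0$, where $p$ vanishes at $0$ to an order less than $d$. As $S$ is
nilpotent and $e_0$ is cyclic, this implies
\begin{equation}\label{reach}
\ran S^d\subseteq\{q(S)x\ ;\ q(0)=0\}.
\end{equation}
Put $y'=\frac12V_+^*V_+y$. Then $y'\in F_+$, $\|y'\|\le2$, and
$\pss{y'}{y}=\frac12\|V_+y\|^2\ge\frac18$. By (iii) and Fact \ref{fproj},
$g(S)y'-y'\to0$ uniformly in $y$. Hence $\pss{g(S)y'}{y}\ne0$. But
$g(S)y'\in\ran S^d$, so by \eqref{reach} there is a polynomial $q$ with $q(0)=0$
and $\pss{q(S)x}{y}\ne0$.

Now fix $\rho$. We have shown that the continuous function
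$(x,y)\mapsto\max_{A\in\A(S)}\re\pss{Ax}{y}$ is positive on the compact set of
pairs considered in (E3). Its minimum there is the required constant $\mu$.
\qed

\section{Restoring nilpotency: the role of the tail}\label{sec3}

We now prove Proposition \ref{ptail}. By \eqref{join} we have to solve
\begin{equation}\label{bezout}
\chi_B\,\chi_C-ac\,\chi_B^\flat\,\chi_C^\sharp=z^N.
\end{equation}
Polynomial solutions are easy to find. The difficulty is to make them come from
a chain with small entries, because these entries are quotients of Hankel
determinants which may nearly vanish. We shall take $\chi_C^\sharp$ to be the
product of $z^k$ and two other factors. One has its zeros at scale $\delta$ and
makes the link small. The other has its zeros at scale $\rho$ and is put in
general position.

\subsection{Hankel determinants}
For a rational function $\Phi$, let $L_\Phi(f)$ be the sum of the residues of
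$f\Phi$ at its finite poles, $f$ being a polynomial. Put
\[
H_j(\Phi)=\det\bigl(L_\Phi(\zeta^{i+i'})\bigr)_{0\le i,i'<j},\qquad H_0(\Phi)=1.
\]
This is the Gram determinant of the bilinear form $L_\Phi(ff')$ on any family of
monic polynomials of degrees $0,\dots,j-1$. It does not change if a polynomial is
added to $\Phi$.

\begin{fact}\label{fhankel}
Let $\Phi$ be a rational function over $\K$, and write $H_j=H_j(\Phi)$.
\begin{enumerate}
\item If the denominator of $\Phi$ in lowest terms has degree $m$, then
$H_m\ne0$.
\item If $\Phi=\chi_C^\sharp/\chi_C$ for a chain $C$ of size $m$, then
$H_1,\dots,H_m$ are non-zero, and the products of $C$ are
\begin{equation}\label{products}
H_{j+1}H_{j-1}/H_j^2,\qquad j=1,\dots,m-1.
\end{equation}
\item Suppose that $\Phi$ is odd, that $Q\Phi$ is a polynomial for some monic $Q$
of degree $m$, and that $H_1,\dots,H_m$ are non-zero. Then every chain $C$ of
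size $m$ with products \eqref{products} satisfies $\chi_C=Q$, and
$\Phi-H_1\chi_C^\sharp/\chi_C$ is a polynomial.
\item If $\Phi$ is odd and $H_{j-1}H_{j+1}\ne0$, then $H_j\ne0$.
\end{enumerate}
\end{fact}

\begin{proof}
Assertion (1) is Kronecker's theorem: the form $L_\Phi(ff')$ is non-degenerate on
the polynomials modulo the denominator. Assertions (2) and (3) are the classical
correspondence between moments, orthogonal polynomials and $J$-fractions; see
\cite[Chapters I and III]{Ch} or \cite[Chapter XI]{W}. In (3), the monic
orthogonal polynomials of $L_\Phi$ satisfy a three-term recurrence with
coefficients \eqref{products}. It has no diagonal term because $\Phi$ is odd, and
the polynomial of degree $m$ is $Q$.

For (4), the moments $\mu_i=L_\Phi(\zeta^i)$ vanish for odd $i$. Separating even
and odd indices gives $H_j=D_{\lceil j/2\rceil}D'_{\lfloor j/2\rfloor}$, where
$D_p=\det(\mu_{2i+2i'})_{0\le i,i'<p}$ and
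$D'_p=\det(\mu_{2i+2i'+2})_{0\le i,i'<p}$. Both factors of $H_j$ occur in
$H_{j-1}H_{j+1}$.
\end{proof}

\subsection{A polynomial in general position}
We keep the notation of Proposition \ref{ptail} and put $h=n-k$. The polynomials
$X_\rho$ and $X$ are even and monic of degree $h$. The polynomials $Y_\rho$ and
$Y$ are even and of degree less than $n$. All polynomials in this section have
coefficients in $\K$.

\begin{fact}\label{fcorr}
Let $X_\varepsilon\to X$ be even monic polynomials of degree $h$, and let
$U_\varepsilon\to Y$ be even polynomials. Let $r$ and $F$ be even polynomials
with $Yr\equiv F$ modulo $X$. Then, for small $\varepsilon$, there are even
polynomials $r_\varepsilon\to r$ with $\deg(r_\varepsilon-r)<h$ and
$U_\varepsilon r_\varepsilon\equiv F$ modulo $X_\varepsilon$.
\end{fact}

\begin{proof}
Multiplication by $Y$ modulo $X$ is an automorphism of the space of even
polynomials of degree less than $h$. Multiplication by $U_\varepsilon$ modulo
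$X_\varepsilon$ converges to it, and the remainder of $F-U_\varepsilon r$ modulo
$X_\varepsilon$ tends to zero.
\end{proof}

\begin{lemma}\label{lgeneric}
Let $\nu\ge h+2n$ be odd. There is an even polynomial $r$ of degree $2n$, with
$Yr\equiv\zeta^{\nu+k}$ modulo $X$, such that the function
\[
\Phi_r=\frac{\zeta^\nu}{Xr}-\frac{Y}{\zeta^kX}
\]
satisfies $H_j(\Phi_r)\ne0$ for $1\le j\le k+2n$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the affine space of even polynomials of degree at most $2n$
which satisfy the congruence. For $r\in\mathcal R$ of degree $2n$, the function
$\Phi_r$ is odd and equals $G_r/(\zeta^kr)$, where $G_r=(\zeta^{\nu+k}-Yr)/X$ is
a polynomial. Hence $H_j(\Phi_r)$ is a polynomial function of $r\in\mathcal R$
divided by a power of the leading coefficient of $r$. We show that it is not
identically zero for two families of indices $j$.

\smallskip
$\bullet$ Let $j=k+2n-2i$, where $0\le2i\le2n-h$. Choose an even polynomial $r_0$
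of degree $2n-2i$ with $r_0(0)\ne0$ and $r=\zeta^{2i}r_0\in\mathcal R$. This is
possible: $Y\zeta^{2i}$ is invertible modulo $X$, and to a solution of degree
less than $h$ we may add any even multiple of $X$ of the right degree, where
$X(0)\ne0$. The congruence shows that $r_0$ is coprime to $X$. So $\Phi_r$ has a
pole of order exactly $k$ at $0$, coming from its second term, and poles of full
multiplicity at the zeros of $r_0$, coming from its first term. It has no other
pole. By Fact \ref{fhankel}(1), $H_j(\Phi_r)\ne0$.

\smallskip
$\bullet$ Let $j=2i$, where $2\le2i\le2n-h$. Choose $r_0\in\mathcal R$ of degree
$2n-2i$, and let $\omega_0$ be its leading coefficient. Apply Fact \ref{fcorr}
with $X_\varepsilon=X$ and $U_\varepsilon=Y\cdot(1-(\varepsilon\zeta)^{2i})$. We
get $r_\varepsilon\to r_0$, with the same degree and leading coefficient as
$r_0$, such that $r=r_\varepsilon\cdot(1-(\varepsilon\zeta)^{2i})\in\mathcal R$.
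Put $\nu'=\nu-h-2n+2i>0$. As $\varepsilon\to0$,
\[
\varepsilon^{\nu'}\Phi_r(w/\varepsilon)\longrightarrow
\frac{w^{\nu'}}{\omega_0(1-w^{2i})}
\]
uniformly on the circle $|w|=2$, which surrounds all the poles. So the Hankel
determinants converge too. By Fact \ref{fhankel}(1), that of order $2i$ of the
limit is non-zero. Rescaling a function or its variable multiplies its Hankel
determinants by non-zero factors. Hence $H_j(\Phi_r)\ne0$ for small
$\varepsilon$.

\smallskip
Since $\K$ is infinite, a single $r\in\mathcal R$ of degree $2n$ satisfies
$H_j(\Phi_r)\ne0$ for all odd $j\in[n,k+2n]$ and all even $j\in[0,2n-h]$. As
$2n-h>n$, every other index $j\in[1,k+2n]$ has both of its neighbours in these
ranges. Fact \ref{fhankel}(4) completes the proof.
\end{proof}

\subsection{Construction of the tail}
By Fact \ref{fsize} there is a block $t'$ of some size $s>2n(n+1)$. Let
$\sigma=\chi_{t'}^\sharp$. This polynomial is even and monic of degree $s-1$, and
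$\sigma(0)\ne0$. Let $t''$ be $t'$ with its first index deleted. By
\eqref{join}, $w^s/\sigma(w)-w$ is a non-zero multiple of
$\chi_{t''}^\sharp/\chi_{t''}$. So Fact \ref{fhankel}(2) gives
\begin{equation}\label{main}
H_j(w^s/\sigma)\ne0\qquad(1\le j\le s-1).
\end{equation}
Put
\[
m=k+2n+s,\qquad N=n+m,\qquad\nu=N-2k=h+2n+s.
\]
Let $r$ be given by Lemma \ref{lgeneric}, and let $\omega$ be its leading
coefficient. None of these objects depends on $\rho$.

The polynomials $\sigma_\rho(\zeta)=\sigma(\zeta/\Lambda)/\sigma(0)$ tend to $1$.
By Fact \ref{fcorr} there are even polynomials $r_\rho\to r$, of degree $2n$ and
with leading coefficient $\omega$, such that
\begin{equation}\label{cong}
Y_\rho\sigma_\rho r_\rho\equiv\zeta^{\nu+k}\quad\text{modulo }X_\rho.
\end{equation}
We use three variables, related by $z=\rho\zeta=\delta w$. Define
\[
Q(z)=\omega^{-1}\rho^{k+2n}\delta^{s-1}\zeta^kr_\rho(\zeta)\sigma(w),\qquad
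\beta=-\frac{\omega}{\sigma(0)}\,\rho^{n+1-l}\Lambda^{1-s}.
\]
Then $Q$ is odd and monic of degree $m-1$, and
\[
z^N+\beta\chi_B^\flat(z)Q(z)
=\rho^N\zeta^k\bigl(\zeta^{\nu+k}-Y_\rho\sigma_\rho r_\rho\bigr).
\]
By \eqref{cong} this is divisible by $\chi_B$. The quotient
\[
R=(z^N+\beta\chi_B^\flat Q)/\chi_B
\]
is even and monic of degree $m$.

Take $a=|\beta|^{1/2}$ and $c=\beta/a$. Since $l\le n$ and
$\Lambda^{1-s}\le\rho^{2n}$, we have $\beta=O(\rho^{2n+1})$, which gives (iii).
It remains to find a chain $C$ satisfying (ii) with $\chi_C=R$ and
$\chi_C^\sharp=Q$. Then \eqref{bezout} holds, and this is (i).

\subsection{Estimating the entries of the tail}
Consider the odd function $W(w)=R(\delta w)/(\delta Q(\delta w))$. It equals
$w+O(1/w)$ at infinity. The formulas above give
\begin{equation}\label{W}
W(w)=\frac{\omega}{\sigma(0)}\,\Lambda^{-s}\,\Phi_\rho(\Lambda w),
\qquad\text{where}\quad
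\Phi_\rho=\frac{\zeta^\nu}{X_\rho r_\rho\sigma_\rho}-\frac{Y_\rho}{\zeta^kX_\rho}.
\end{equation}
The poles of $W$ lie among the zeros of $\sigma$ and the points $\zeta/\Lambda$
with $\zeta^kr_\rho(\zeta)=0$. The latter points are $O(1/\Lambda)$. Write
$L_W=L_1+L_2$, where $L_1$ and $L_2$ collect the residues at these two sets of
points.

\smallskip
$\bullet$ Fix an annulus centred at $0$ which contains the zeros of $\sigma$ in
its interior. On its boundary $W(w)\to w^s/\sigma(w)$ uniformly. Indeed, the
first term of \eqref{W} has this limit because $\nu=h+2n+s$, and the second term
is $O(\Lambda^{-s-1})$ because $\deg Y_\rho<k+h$. Therefore
$L_1(f)\to L_{w^s/\sigma}(f)$ for every polynomial $f$. Moreover $L_1$ vanishes
on all multiples of $\sigma$.

\smallskip
$\bullet$ Fix a circle $\mathcal C$ centred at $0$ which surrounds the zeros of
$Xr$. On $\mathcal C$ we have $\Phi_\rho\to\Phi_r$ uniformly. With
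$\eta=\omega\Lambda^{-s-1}/\sigma(0)$,
\[
L_2(f)=\frac{\eta}{2\pi i}\int_{\mathcal C}f(\zeta/\Lambda)\Phi_\rho(\zeta)\,d\zeta.
\]

In particular $L_2(f)=O(\eta)\to0$ for each fixed $f$, and so
\begin{equation}\label{low}
H_j(W)\to H_j(w^s/\sigma)\ne0\qquad(1\le j\le s-1).
\end{equation}
For the higher determinants we use the polynomials
\[
f_i(w)=w^i\quad(0\le i\le s-2),\qquad
g_i(w)=\frac{\sigma(w)}{\sigma(0)}(\Lambda w)^i\quad(0\le i<k+2n).
\]
We have $g_i(\zeta/\Lambda)=\sigma_\rho(\zeta)\zeta^i\to\zeta^i$, and $L_1$
vanishes on the multiples of $g_i$. Hence
\begin{gather*}
L_W(f_if_{i'})=L_{w^s/\sigma}(w^{i+i'})+o(1),\qquad L_W(f_ig_{i'})=O(\eta),\\
L_W(g_ig_{i'})=\eta\bigl(L_{\Phi_r}(\zeta^{i+i'})+o(1)\bigr).
\end{gather*}
Compute the Gram determinant of $f_0,\dots,f_{s-2},g_0,\dots,g_{j-1}$ by taking
the Schur complement of the first block, which is invertible by \eqref{main}.
Since $g_i$ has degree $s-1+i$ and leading coefficient $\Lambda^i/\sigma(0)$, we
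obtain, for $0\le j\le k+2n$,
\begin{equation}\label{high}
H_{s-1+j}(W)=\sigma(0)^{2j}\Lambda^{-j(j-1)}\eta^j
\bigl(H_{s-1}(w^s/\sigma)\,H_j(\Phi_r)+o(1)\bigr).
\end{equation}

By \eqref{low}, \eqref{high} and Lemma \ref{lgeneric}, the determinants
$H_1(W),\dots,H_{m-1}(W)$ are non-zero for small $\rho$. The quotient
$H_{j+1}(W)H_{j-1}(W)/H_j(W)^2$ is $O(1)$ for $j<s-1$, is $O(\eta)$ for $j=s-1$,
and is $O(\Lambda^{-2})$ for $s\le j\le m-2$. So these quotients are bounded, and
so is $H_1(W)$.

By Fact \ref{fhankel}(3) there is a chain $C'$ of size $m-1$, with forward
entries $1$ and bounded backward entries, such that
\[
\chi_{C'}(w)=\delta^{1-m}Q(\delta w),\qquad
W=w+H_1(W)\,\chi_{C'}^\sharp/\chi_{C'}.
\]
Join the $1\times1$ zero matrix to $C'$ by the link $(1,-H_1(W))$, and let $C$ be
$\delta$ times the result. Then $C$ satisfies (ii) and $\chi_C^\sharp=Q$. By
\eqref{join}, $\chi_C/\chi_C^\sharp=R/Q$, so $\chi_C=R$. Proposition \ref{ptail}
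is proved. \qed

\section{Passing to the limit: proof of Theorem \ref{th1}}\label{sec4}

Start from a block $t_0$ of size $3$ with $\|t_0\|\le1/2$. For $n\ge1$ let $t_n$
be a $\tau_n$-extension of $t_{n-1}$, and let $d_n$ be its size. Put
$\varepsilon_n=\sum_{j>n}\tau_j$. Let $M_n\ge1$ be an upper bound for
$\sum_jj|q_j|$, where $\sum_jq_jz^j$ ranges over the polynomials $q_A$,
$A\in\A(t_n)$. We require that $\varepsilon_0\le1/2$ and that, for $n\ge1$,
\begin{equation}\label{small}
\varepsilon_n\le\frac1{nM_n},\qquad
\varepsilon_n\le\frac{2^{-nd_n}}{d_n},\qquad
\varepsilon_n\le\frac{\mu_n}4.
\end{equation}
The last condition is imposed only if $t_n$ is a connecting extension, and
$\mu_n$ is then its constant. All three bounds are known once $t_n$ has been
built. They are met by taking $\tau_{n+1}$ small enough and
$\tau_{j+1}\le\tau_j/2$ for all $j$.

Let $P_n$ be the projection of the complex space $\ell_2(\N)$ onto
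$K_n=\C^{d_n}$. Given an operator $A$ on $K_n$, form $A\boxplus A$ on $K_{n+1}$,
apply the same operation to get an operator on $K_{n+2}$, and so on. Each of
these matrices is the upper left corner of the next. Together they define a
block-diagonal operator $\widehat A$ on $\ell_2(\N)$, whose first block is $A$
and whose other blocks are $A$, $JAJ$ or $0$. Thus $\|\widehat A\|=\|A\|$, the
map $A\mapsto\widehat A$ is linear and multiplicative, and
$\widehat{A\boxplus A}=\widehat A$.

By (E1), $\|\widehat{t_{n+1}}-\widehat{t_n}\|\le\tau_{n+1}$. So the operators
$\widehat{t_n}$ are contractions, and they converge in norm to a contraction $T$
with $\|T-\widehat{t_n}\|\le\varepsilon_n$. Each $\widehat{t_n}$ is tridiagonal,
with zero diagonal and entries in $\K$. Hence the same is true of $T$.

\begin{proposition}\label{plimit}
The operator $T$ is quasinilpotent. If infinitely many of the extensions are
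connecting, then $T$ has no non-trivial invariant closed subspace in the complex
space $\ell_2(\N)$.
\end{proposition}

\begin{proof}
For contractions $A$ and $A'$ we have $\|A^j-A'^j\|\le j\|A-A'\|$. So
\eqref{small} gives $\|T^{d_n}\|\le d_n\varepsilon_n\le2^{-nd_n}$, and $T$ is
quasinilpotent. It also gives
\begin{equation}\label{transfer}
\|q_A(T)-\widehat A\|\le1/n\qquad(A\in\A(t_n)).
\end{equation}

For $x,y\in K_m$ put $\Psi_m(x,y)=\max_{A\in\A(t_m)}\re\pss{Ax}{y}\ge0$. By (E2),
for $x,y\in K_{m+1}$,
\begin{equation}\label{rec}
\Psi_{m+1}(x,y)\ge\tfrac12\sum_{\pm}\Psi_m(V_\pm x,V_\pm y)
-\tau_{m+1}\|x\|\,\|y\|.
\end{equation}
Suppose that $t_n$ is a connecting extension, and let $x_0,y_0\in K_{n-1}$ be
unit vectors. We claim that for all $m\ge n$ and all $x,y\in K_m$,
\begin{equation}\label{bell}
\Psi_m(x,y)\ge\mu_n\bigl(1-16\|x-x_0\|^2-16\|y-y_0\|^2\bigr)
-\frac{\|x\|^2+\|y\|^2}2\sum_{j=n+1}^m\tau_j.
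\end{equation}
Consider first $m=n$. If $\|x-x_0\|>1/4$ or $\|y-y_0\|>1/4$, the right-hand side
is negative. Otherwise $\|x\|,\|y\|\le2$ and
$\|V_-x\|,\|V_+y\|\ge1-\sqrt2/4>1/2$, so (E3) applies. To pass from $m$ to $m+1$,
insert \eqref{bell} into \eqref{rec}. By \eqref{aver}, the averages of
$\|V_\pm x\|^2$ and of $\|V_\pm x-x_0\|^2=\|V_\pm(x-x_0)\|^2$ are at most
$\|x\|^2$ and $\|x-x_0\|^2$, and similarly for $y$. This proves the claim.

Now let $x,y\in\ell_2(\N)$ be unit vectors. Choose $n$ such that $t_n$ is a
connecting extension and $K_{n-1}$ contains unit vectors $x_0$ and $y_0$ within
$1/8$ of $x$ and $y$. For $m\ge n$, the vectors $P_mx$ and $P_my$ are also within
$1/8$ of $x_0$ and $y_0$. By \eqref{bell} and \eqref{small} there is
$A\in\A(t_m)$ with
\[
\re\pss{AP_mx}{P_my}\ge\mu_n/2-\varepsilon_n\ge\mu_n/4.
\]
The contraction $\widehat A$ commutes with $P_m$ and agrees with $A$ on $K_m$. So
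\eqref{transfer} yields
\[
\re\pss{q_A(T)x}{y}\ge\frac{\mu_n}4-\|x-P_mx\|\,\|y-P_my\|-\frac1m.
\]
As $n$ is fixed, this is positive for large $m$. Hence no unit vector $y$ is
orthogonal to the orbit of $x$, and $x$ is cyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1} and Corollary \ref{cor}]
Take $\K=\R$ and use Proposition \ref{pstep} at every step. The matrix of $T$ has
the required form, and Proposition \ref{plimit} deals with the complex space. A
non-trivial invariant closed subspace of the real space would give one of the
complex space by complexification. Finally, $H_{\mathrm{ev}}$ and its orthogonal
complement are both invariant under $T^2$.
\end{proof}

\section{Making all vectors supercyclic: proof of Theorem \ref{th2}}\label{sec5}

The second kind of step needs no fold. We change the characteristic polynomial
of $t$ slightly, and then attach a tail.

\begin{proposition}\label{ppower}
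Let $t$ be a block of size $d\ge3$, let $p\in\K[z]$ be a non-zero odd polynomial
of degree less than $d$, and let $\tau>0$. There exist $\gamma>0$ and a
$\tau$-extension $S$ of $t$, with maps $V_\pm$ of the first kind, such that
\[
\|\gamma^{-1}S^d-p(t)\oplus0\|\le\tau.
\]
\end{proposition}

\begin{proof}
Let $p_kz^k$ be the term of lowest degree of $p$, and put $\gamma=\rho^{d-k}$.
The function $\chi_t^\sharp/(z^d-\gamma p)$ is odd. As $\rho\to0$, its Hankel
determinants tend to those of $\chi_t^\sharp/\chi_t$. By Fact \ref{fhankel}(2)
and (3), for small $\rho$ there is a chain $B$ with $\chi_B=z^d-\gamma p$ whose
products tend to those of $t$. We give $B$ the same forward entries as $t$, so
that $B\to t$. Proposition \ref{ptail} applies, with $n=d$, $l=0$,
$X=\zeta^{d-k}-p_k$ and $Y=\chi_t^\flat(0)$. Let $S$ be the resulting block.

We have $S\to t\oplus0$, which gives (E1) for small $\rho$. It follows that
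$q_A(S)\to A\oplus0$ uniformly for $A\in\A(t)$. Taking $A=(A_++A_-)/2$ and
normalizing as in Section \ref{sec2}, we get (E2).

By (iii), $\gamma^{-1}(S^d-B^d\oplus C^d)\to0$. By the Cayley--Hamilton theorem,
$\gamma^{-1}B^d=p(B)\to p(t)$. Finally, by (ii),
\[
\gamma^{-1}\|C^d\|=O(\Lambda^d\rho^k)=O\bigl(\Lambda^{d-k(d+1)}\bigr)\to0,
\]
since $k\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $(p_i)_{i\ge1}$ be a sequence, with $\deg p_i\le i$, in which every non-zero
odd polynomial with rational coefficients occurs infinitely often. If $\K=\C$,
``rational'' means having rational real and imaginary parts. We run the
construction of Section \ref{sec4} over $\K$. For odd $n$ we use Proposition
\ref{pstep}. For $n=2i$ we use Proposition \ref{ppower} with $t=t_{n-1}$ and
$p=p_i$, which is allowed since $d_{n-1}>i$. This yields a number $\gamma_n$, and
we add to \eqref{small} the requirement $\varepsilon_n\le\gamma_n/(nd_{n-1})$. By
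Proposition \ref{plimit}, the limit operator $T$ has no non-trivial invariant
closed subspace in $H$.

For $n=2i$ we have
\[
\|\gamma_n^{-1}T^{d_{n-1}}-p_i(T)\|\le\frac1n+\tau_n
+\bigl\|p_i(\widehat{t_{n-1}})-p_i(T)\bigr\|.
\]
The right-hand side tends to zero along any subsequence on which $p_i$ is
constant. The sizes $d_{n-1}$ are odd. Hence, for every odd $p\in\K[z]$, the
operator $p(T)$ is a norm limit of positive multiples of odd powers of $T$.
Multiplying by $T$, we see that for every even $q\in\K[z]$ with $q(0)=0$, the
operator $q(T)$ is a norm limit of positive multiples of powers of $T^2$.

Let $U$ be the restriction of $T^2$ to $H_{\mathrm{ev}}$. It is tridiagonal in
the orthonormal basis $(e_{2j})_{j\ge0}$. Let $x\in H_{\mathrm{ev}}$ be non-zero.
Since $T$ has no non-trivial invariant closed subspace, $Tx$ is non-zero and
cyclic. So $\{q(T)x\ ;\ q(0)=0\}$ is dense in $H$. The orthogonal projection onto
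$H_{\mathrm{ev}}$ sends $q(T)x$ to $q_{\mathrm{ev}}(T)x$, where $q_{\mathrm{ev}}$
is the even part of $q$. Therefore the vectors $q(T)x$, with $q$ even and
$q(0)=0$, are dense in $H_{\mathrm{ev}}$. Each of them lies in the closure of
$\{\lambda U^nx\ ;\ \lambda>0,\ n\ge0\}$. Identifying $H_{\mathrm{ev}}$ with $H$
finishes the proof.
\end{proof}

\end{document}
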